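\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\bM}{\mathbf M}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title{A tracial bicommutant theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a separable tracial von Neumann algebra embeds into an ultraproduct II$_1$ factor as its own relative bicommutant if and only if all of its bounded subsets with relative property (T) are precompact. This condition is strictly weaker than the Haagerup property. We also show that Popa's bicommutant conjecture fails in every ultraproduct II$_1$ factor.
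\end{abstract}
\maketitle

Separable unital subalgebras of massive C$^*$-algebras tend to be equal to their relative bicommutants. Voiculescu proved this for the Calkin algebra (\cite{Vo}) and Farah proved it for ultraproducts of primitive C$^*$-algebras (\cite{Fa}). For a separable subalgebra $P$ of an ultraproduct II$_1$ factor\footnote{By this we mean a tracial ultraproduct $\prod_\cU M_j$ of finite factors whose dimensions tend to infinity along a fixed free ultrafilter $\cU$ on $\bbN$. Subalgebras are unital, embeddings preserve the trace, and `separable' and `precompact' refer to $\|\cdot\|_2$.} $\bM$ the identity
\begin{equation}\tag{B}\label{B}
(P'\cap\bM)'\cap\bM=P
\end{equation}
may fail, since $P'\cap \bM$ may be trivial. Popa proved \eqref{B} for amenable $P$ and conjectured that \eqref{B} implies amenability (\cite[Theorem~2.1 and Conjecture~2.3.1]{Po14}). This is the first of the two problems recorded in the introduction to \cite{Fa}. Ma has recently refuted the conjecture by finding a crossed product $P=R\rtimes\bbF_2$, with $R$ the hyperfinite II$_1$ factor, which satisfies \eqref{B} in its own ultrapower (\cite{Ma}). This leaves two questions. Which algebras can satisfy \eqref{B}? And does the conjecture survive in $R^\cU$, or in ultraproducts of matrix algebras? We answer both.

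A \emph{Markov map} on $(P,\tau)$ is a unital, trace-preserving, completely positive map. A \emph{deformation} is a sequence of Markov maps that converges to the identity pointwise in $\|\cdot\|_2$. An operator norm bounded set $X\subseteq P$ is \emph{rigid} if every deformation converges uniformly on $X$. This is Popa's relative property (T) (\cite[\S4]{Po06}) with subsets in place of subalgebras, as in Cornulier's work on groups (\cite{Co}).

\begin{theorem}\label{T1}
For a separable tracial von Neumann algebra $P$ the following are equivalent.
\begin{enumerate}
\item Some embedding of $P$ into an ultraproduct II$_1$ factor satisfies \eqref{B}.
\item Some embedding of $P$ into an ultraproduct II$_1$ factor has separable relative bicommutant.
\item $(P'\cap N^\cU)'\cap N^\cU=P$ for every existentially closed II$_1$ factor $N\supseteq P$.
\item Every rigid subset of $P$ is precompact.
\end{enumerate}
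\end{theorem}

Recall that $P$ has the \emph{Haagerup property} if it has a deformation consisting of maps that are compact on $L^2(P)$ (see \cite{Jo}). Such a deformation can converge uniformly on a bounded set only if the set is precompact. On the other hand, the unit ball of a diffuse algebra is never precompact.

\begin{corollary}\label{C2}
Every separable tracial von Neumann algebra with the Haagerup property has an embedding that satisfies \eqref{B}. An algebra containing a diffuse subalgebra with relative property (T) has none. \qed
\end{corollary}

For free group factors the ambient ultraproduct can be prescribed.

\begin{theorem}\label{T3}
Let $2\le d<\infty$. Every ultraproduct II$_1$ factor, and in particular each of $R^\cU$ and $\prod_\cU M_j(\bbC)$, contains a copy of $L(\bbF_d)$ that satisfies \eqref{B}.
\end{theorem}

These results suggest repairing Popa's conjecture by replacing amenability with the Haagerup property. Even this is false, and most of the paper is devoted to the counterexample.

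\begin{theorem}\label{T4}
There is a separable II$_1$ factor $P=L^\infty(Y)\rtimes\bbF_8$ that satisfies the conditions of Theorem~\ref{T1} and does not have the Haagerup property.
\end{theorem}

Thus the failure of the Haagerup property in a II$_1$ factor need not be witnessed by any rigid set. The closest earlier result is due to Chifan and Ioana, who showed that it need not be witnessed by a diffuse rigid subalgebra (\cite{CI}; see \S\ref{S.CR}). The corresponding question about subsets of groups was raised in \cite{AW} and \cite[Question~2.1.5]{Co}. Our factor is not presented as a group factor, and we make no claim about groups.

The proof of Theorem~\ref{T1} uses countable saturation and operator-valued semicircular elements. The proof of Theorem~\ref{T3} uses the homology covers of Arzhantseva, Guentner and \v Spakula (\cite{AGS}). The proof of Theorem~\ref{T4} uses a Gaussian Markov chain on a tree and Talagrand's transportation inequality.

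\section{Saturation and rigid sets}\label{S.Sat}

A vector $\zeta$ in a $P$-bimodule is \emph{tracial} if $(x\zeta|\zeta)=(\zeta x|\zeta)=\tau(x)$ for all $x\in P$. Markov maps correspond to tracial vectors via $(x\zeta y|\zeta)=\tau(\Phi(x)y)$ (see \cite[\S1.1]{Po06}). In this situation $\|x\zeta-\zeta x\|^2=2\re(x-\Phi(x)|x)$, and since $\Phi$ is a contraction on $L^2(P)$ we have
\begin{equation}\label{E.dict}
\|x-\Phi(x)\|_2^2\le 2\re(x-\Phi(x)|x)\le 2\|x\|_2\|x-\Phi(x)\|_2 .
\end{equation}
Fix a dense sequence $(a_i)$ in the unit ball of $P$, and let $\cV_k$ be the set of Markov maps such that $\|\Phi(a_i)-a_i\|_2\le 1/k$ for $i\le k$. A bounded set $X$ is rigid if and only if
\[
\lim_{k\to\infty}\ \sup_{\Phi\in\cV_k}\ \sup_{x\in X}\|\Phi(x)-x\|_2=0.
\]

A tracial von Neumann algebra $N$ is \emph{existentially closed} if for every element $s$ of a tracial extension of $N$, any finitely many $^*$-moments of $s$ with coefficients in $N$ can be approximated by those of an element of $N$ of norm at most $\|s\|$. Every separable tracial von Neumann algebra is contained in an existentially closed II$_1$ factor (see \cite{FGHS}). The idea of the following lemma is taken from the work of Ioana and Tan (\cite{IT}).

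\begin{lemma}\label{L.ec}
Suppose $N$ is existentially closed, $\Psi$ is a Markov map on $N$, $F\subseteq N$ is finite and $\e>0$. Then there is $s\in N$ such that $\|s\|\le2$ and
\[
\bigl|\,\|[s,x]\|_2^2-2\re(x-\Psi(x)|x)\bigr|<\e\qquad\text{for all }x\in F.
\]
\end{lemma}

\begin{proof}
The map $\eta=\frac12(\Psi+\Psi^*)$, with the adjoint computed on $L^2(N)$, is a $\tau$-symmetric Markov map. By \cite{Sh} some tracial extension of $N$ contains an $N$-valued semicircular element $s$ of covariance $\eta$. It satisfies $s=s^*$, $\|s\|\le2$ and $E_N(sxs)=\eta(x)$ for $x\in N$. Hence
\[
\|[s,x]\|_2^2=2\|x\|_2^2-2\tau(x^*\eta(x))=2\re(x-\Psi(x)|x),
\]
and the conclusion follows because $N$ is existentially closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Clearly (3) implies (1) and (1) implies (2).

Assume (2), and let $(b_i)$ be dense in $(P'\cap\bM)'\cap\bM$. Suppose that a rigid subset $X$ of the unit ball of $P$ is not precompact, so that it has an infinite $2c$-separated subset for some $c>0$. Every unitary $u\in\bM$ is a tracial vector in the $P$-bimodule $L^2(\bM)$. By \eqref{E.dict} and rigidity, for every $m$ there is $k(m)$ such that each $x\in X$ satisfies
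\begin{equation}\label{E.type}
\sup_{u}\Bigl(\|[u,x]\|_2-2k(m)\max_{i\le k(m)}\|[u,a_i]\|_2\Bigr)\le \frac1m .
\end{equation}
Here $u$ ranges over the unitaries of $\bM$. Writing $u=\exp(i\pi h)$ with $h$ a self-adjoint contraction, we see that \eqref{E.type} is a closed condition on $x$. Consider the type consisting of \eqref{E.type} for all $m$, $\|x\|\le 1$, and $\|x-b_i\|_2\ge c$ for all $i$. Each of its finite subsets is realized in $X$. Since $\bM$ is countably saturated (\cite[Proposition~4.11]{FHS}), the type is realized by some $x\in\bM$. By \eqref{E.type} this $x$ commutes with all unitaries in $P'\cap\bM$, which contradicts the density of $(b_i)$. Hence (4) holds.

Assume (4). Fix an existentially closed $N\supseteq P$ and an element $x=(x_j)$ of $(P'\cap N^\cU)'\cap N^\cU$ with $\|x_j\|\le1$. Let $y_j=E_P(x_j)$. We claim that for every $m$ there is $k$ such that the set
\[
J_{m,k}=\{j:\|x_j-\Phi(y_j)\|_2\le 1/m\text{ for all }\Phi\in\cV_k\}
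\]
belongs to $\cU$. Otherwise fix an offending $m$, and let $k(j)$ be the largest $k\le j$ such that $j\notin J_{m,k}$. It is defined for $\cU$-many $j$ and tends to infinity along $\cU$. Choose $\Phi_j\in\cV_{k(j)}$ with $\|x_j-\Phi_j(y_j)\|_2>1/m$. Lemma~\ref{L.ec} applied to $\Phi_j\circ E_P$, together with \eqref{E.dict}, gives $s_j\in N$ such that
\[
\|s_j\|\le 2,\qquad \|[s_j,x_j]\|_2>1/m,\qquad \max_{i\le k(j)}\|[s_j,a_i]\|_2^2\le 3/k(j).
\]
Then $(s_j)\in P'\cap N^\cU$ does not commute with $x$. This contradiction proves the claim.

Let $J_m=J_{m,k}\in\cU$ be as in the claim. Taking $\Phi=\id$ shows that $x=(y_j)$. Applying $E_P$ shows that $\|y_j-\Phi(y_j)\|_2\le1/m$ for $j\in J_m$ and $\Phi\in\cV_k$. Suppose that the distance from $x$ to $P$ is greater than some $c>0$. We can then recursively choose $j(m)\in J_1\cap\dots\cap J_m$ so that $\|y_{j(m)}-y_{j(l)}\|_2>c$ for all $l<m$. Each $J_m$ contains $j(l)$ for all but finitely many $l$, and therefore $\{y_{j(l)}:l\ge1\}$ is rigid. As it is not precompact, this contradicts (4). Hence $x\in P$, and (3) holds.
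\end{proof}

\section{Free groups and homology covers}\label{S.Free}

To prove Theorem~\ref{T3} we implement Haagerup's multipliers $t^{|\gamma|}$ (\cite{Ha}) by symmetries in matrix algebras. On a prescribed ball of the free group this was done in \cite[Lemma~2.1]{Ma}. We need to control all elements of a finite quotient at once, and the construction of \cite{AGS} makes this possible.

Let $S$ be a basis of $\bbF_d$. For every $n$ fix a finite quotient $Q_n$ of $\bbF_d$ in which all nontrivial elements of length at most $n$ remain nontrivial. Its Cayley graph has edge set $\cE_n=Q_n\times S$, with $(q,s)$ joining $q$ to $qs$, and it has no cycles of length at most $n$. Identify $(\bbZ/2)^{\cE_n}$ with the power set of $\cE_n$. Let $G_n$ be the image of the homomorphism
\[
\bbF_d\to(\bbZ/2)^{\cE_n}\rtimes Q_n,\qquad s\mapsto(\{(1,s)\},s),
\]
and write its elements as $g=(c(g),\bar g)$. A word representing $g$ spells a path from $1$ to $\bar g$, and $c(g)$ is the set of edges that this path crosses an odd number of times. We have $c(gh)=c(g)+\bar g c(h)$.

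\begin{lemma}[cf.\ \cite{AGS}]\label{L.AGS}
If $|c(g)|\le n$ then $g$ is represented by a word of length $|c(g)|$.
\end{lemma}

\begin{proof}
The set $c(g)$ is too small to contain a cycle, and so it is a forest. Its vertices of odd degree are $1$ and $\bar g$, or there are none if $\bar g=1$. It is therefore a (possibly empty) simple path from $1$ to $\bar g$. The word spelled by this path represents $g$.
\end{proof}

Let $\Omega_n=(\bbZ/n!)^{\cE_n}$ and $A_n=B(\ell^2(G_n\times\Omega_n))$. Let $\lambda$ be the representation of $G_n$ in $A_n$ by left translation of the first coordinate.

\begin{lemma}\label{L.sym}
If $3\le m\le n$ then there is a unitary $u\in A_n$ such that every $x=\sum_{h\in G_n}x(h)\lambda_h$ satisfies
\[
\|[u,x]\|_2^2=2\sum_{h\in G_n}\bigl(1-(1-2/m)^{|c(h)|}\bigr)|x(h)|^2 .
\]
\end{lemma}

\begin{proof}
For $\omega\in\Omega_n$ let $W(\omega)$ be the set of edges $e$ such that $m$ divides $\omega_e$. If $\omega$ is uniformly distributed then the edges belong to $W(\omega)$ independently, each with probability $1/m$. Let $u$ be multiplication by
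\[
u(g,\omega)=(-1)^{|W(\omega)\cap c(g^{-1})|}.
\]
The set $c((hg)^{-1})+c(g^{-1})=\bar g^{-1}c(h^{-1})$ has $|c(h)|$ elements. Hence the average of $u(hg,\omega)u(g,\omega)$ is $(1-2/m)^{|c(h)|}$, which proves the formula for $x=\lambda_h$. The commutator $[u,\lambda_h]$ is a diagonal matrix times $\lambda_h$, and these commutators are therefore mutually orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $\bM=\prod_\cU M_j$. If $n(j)$ tends to infinity along $\cU$ slowly enough, then $A_{n(j)}$ embeds unitally into a corner $e_jM_je_j$ with $\lim_\cU\tau(e_j)=1$. Passing to these corners does not change $\bM$, and so we may assume $e_j=1$. For $\gamma\in\bbF_d$ let $\lambda_\gamma\in\bM$ be given by the images of $\gamma$ in the groups $G_{n(j)}$. Since $\tau(\lambda_\gamma)=0$ for $\gamma\ne1$, these unitaries generate a copy $P$ of $L(\bbF_d)$.

It suffices to prove that every $x\in(P'\cap\bM)'\cap\bM$ orthogonal to $P$ is zero. Let $C_j$ be the linear span of $\lambda(G_{n(j)})$. Being a finite-dimensional subalgebra of a factor, $C_j$ is equal to its relative bicommutant in $M_j$. The relative commutant of an ultraproduct of subalgebras is the ultraproduct of their relative commutants (\cite[\S1.6]{Po14}). As $x$ commutes with $\prod_\cU(C_j'\cap M_j)$, we can write $x=(x_j)$ with $x_j\in C_j$. Since $x\perp P$, Lemma~\ref{L.AGS} implies that
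\[
\lim_{j\to\cU}\sum_{|c(h)|\le r}|x_j(h)|^2=0\qquad\text{for every }r.
\]
By Lemma~\ref{L.sym}, for every $m\ge3$ there is a unitary $u\in\bM$ such that $\|[u,x]\|_2^2=2\|x\|_2^2$ and $\|[u,\lambda_s]\|_2^2=4/m$ for all $s\in S$. Countable saturation provides a unitary $u\in P'\cap\bM$ with $\|[u,x]\|_2^2=2\|x\|_2^2$. Therefore $x=0$.
\end{proof}

\section{Couplings and Talagrand's inequality}\label{S.Coup}

Suppose a finitely generated free group $\Gamma$ acts on a standard probability space $(Y,\mu)$, preserving $\mu$. A \emph{coupling} is a probability measure $\nu$ on $Y\times Y$ with both marginals equal to $\mu$. Points of $Y\times Y$ are denoted $(w,w')$, and $\Gamma$ acts on them diagonally. The formula
\[
d_\nu(x)=\Bigl(\int|x(w)-x(w')|^2\,d\nu\Bigr)^{1/2}
\]
defines a seminorm on $L^2(\mu)$, and $d_\nu(x)\le2\|x\|_2$. A sequence of couplings $(\nu_j)$ is \emph{admissible} if $d_{\nu_j}(x)\to0$ for all $x\in L^2(\mu)$ and $\|\gamma\nu_j-\nu_j\|\to0$ (in the total variation norm) for all $\gamma\in\Gamma$. A bounded subset of $L^\infty(\mu)$ is \emph{stable} if $d_{\nu_j}\to0$ uniformly on it for every admissible sequence.

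The following is a variant of Ioana's description of rigid actions (\cite{Io}).

\begin{lemma}\label{L.coup}
Let $P=L^\infty(Y)\rtimes\Gamma$.
\begin{enumerate}
\item If all stable sets are precompact then so are all rigid subsets of $P$.
\item If $P$ has the Haagerup property then there is an admissible sequence $(\nu_j)$ such that each of the bilinear forms $\int x(w)y(w')\,d\nu_j$ is given by a compact operator on $L^2(\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given a coupling $\nu$, let $\tilde\nu$ be a convex combination of all $\gamma\nu$ with positive weights. It is a quasi-invariant coupling. Let $\kappa$ be the associated unitary representation of $\Gamma$ on $L^2(\tilde\nu)$. The formulas
\begin{align*}
(au_\gamma)(h\otimes\delta_g)&=a(w)\,\kappa_\gamma h\otimes\delta_{\gamma g},\\
(h\otimes\delta_g)(au_\gamma)&=a(g^{-1}w')\,h\otimes\delta_{g\gamma}
\end{align*}
make $L^2(\tilde\nu)\otimes\ell^2(\Gamma)$ into a $P$-bimodule. With $h=(d\nu/d\tilde\nu)^{1/2}$, the vector $\zeta=h\otimes\delta_1$ is tracial. If $x=\sum_\gamma x_\gamma u_\gamma$ then the $\gamma$-th coordinate of $x\zeta-\zeta x$ is $x_\gamma(w)\kappa_\gamma h-x_\gamma(w')h$. Its norm differs from $d_\nu(x_\gamma)$ by at most
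\[
\|x\|\,\|\kappa_\gamma h-h\|_2\le\|x\|\,\|\gamma\nu-\nu\|^{1/2}.
\]
Hence the vectors associated with an admissible sequence asymptotically commute with $P$, and they define a deformation. If $X\subseteq P$ is rigid, then the same estimate and \eqref{E.dict} show that $\{x_\gamma:x\in X\}$ is stable, and therefore precompact, for each $\gamma$. The Markov maps $au_\gamma\mapsto t^{|\gamma|}au_\gamma$ (\cite{Ha}) converge to the identity uniformly on $X$ as $t\to1$. So $\sum_{|\gamma|>r}\|x_\gamma\|_2^2\to0$ uniformly on $X$ as $r\to\infty$, and $X$ is precompact.

(2) Let $(\Phi_j)$ be a compact deformation, with tracial vectors $\zeta_j$. As in \cite[Lemma~2.1]{Io}, define $\nu_j$ by $\int a(w)b(w')\,d\nu_j=(a\zeta_jb|\zeta_j)=\tau(\Phi_j(a)b)$. Then $d_{\nu_j}(a)=\|a\zeta_j-\zeta_ja\|$. The coupling $\gamma\nu_j$ is obtained in the same way from the vector $u_\gamma\zeta_ju_\gamma^*$, and so $\|\gamma\nu_j-\nu_j\|\le2\|u_\gamma\zeta_j-\zeta_ju_\gamma\|$.
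\end{proof}

From now on $(Y,\mu)$ is the Gaussian space of a separable real Hilbert space $K$. It is generated by centered jointly Gaussian variables $w(\xi)$, for $\xi\in K$, whose covariance is the inner product. For a closed subspace $V$ we write $p_V$ for the projection to $V$, $w_V$ for the family $(w(\xi))_{\xi\in V}$, and $E_V$ for the conditional expectation given $w_V$. If $x$ is a function of $w_V$ and $T\colon V\to K$ is a linear isometry, then $x^T$ is obtained by substituting $w(T\xi)$ for $w(\xi)$. The same notation applies to functions of $(w_V,w'_V)$. Two couplings \emph{agree on} $V$ if they give the same law to $(w_V,w_V')$.

For $0<\rho<1$ let $\mu_\rho$ be the law of $(w,\rho w+\sqrt{1-\rho^2}\,\tilde w)$, where $w$ and $\tilde w$ are independent with law $\mu$. This coupling is symmetric and invariant under the orthogonal group of $K$. The Ornstein--Uhlenbeck operator $U_\rho$ acts on the $n$-th Wiener chaos as multiplication by $\rho^n$, and $d_\rho:=d_{\mu_\rho}$ satisfies
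\[
d_\rho(x)^2=2(x-U_\rho x|x)\ge\|x-U_\rho x\|_2^2.
\]

The next lemma says that a bounded amount of information can be resampled by reweighting $\mu_\rho$, and that the weight is insensitive to small rotations. It is essential that $\omega$ does not depend on the dimension.

\begin{lemma}\label{L.Tal}
For $0<\rho<1$ and $k\in\bbN$ there is a function $\omega$ with $\lim_{t\to0}\omega(t)=0$ and the following property. Suppose $Z\subseteq V\subseteq K$ are closed subspaces and $f$ is a function of $w_V$ with at most $k$ values. Then there is a function $D\ge0$ of $(w_V,w_V')$ such that, with expectations taken in $\mu_\rho$,
\begin{enumerate}
\item[(a)] $\bbE(D\mid w,w'_{Z^\perp})=\bbE(D\mid w_{Z^\perp},w')=1$, so that $D\mu_\rho$ is a coupling;
\item[(b)] $\bbE|D^T-D|\le\omega(\|T-\id_V\|)$ for every linear isometry $T\colon V\to K$;
\item[(c)] if $x,x_0\in L^2(\mu)$ and $x_0$ is a function of $f$ and $w_{V^\perp}$, then
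\[
d_{D\mu_\rho}(x)\ge\|x-E_{Z^\perp}x\|_2-2d_{\rho^2}(x)-3\|x-x_0\|_2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be the standard Gaussian measure on $\bbR^n$ or $\bbR^\bbN$ and let $m(B)>0$. By Talagrand's inequality (\cite[Theorem~1.1]{Ta}), $m(\,\cdot\mid B)$ and $m$ have a joint realization in which the mean square of the $\ell^2$-distance is at most $2\log(1/m(B))$. It is built one coordinate at a time from conditional distribution functions, and so it depends measurably on parameters.

Let $v$ have law $\mu$. Condition on $v_{V\ominus Z}$ and on the value of $f(v)$, and apply the above to the conditional law of $v_Z$. A distribution on $k$ points has entropy at most $\log k$. We thus obtain $\hat v$ with law $\mu$ such that
\begin{itemize}
\item $\hat v_{Z^\perp}=v_{Z^\perp}$ and $\bbE\|v-\hat v\|^2\le2\log k$,
\item $\hat v_Z$ is independent of $(v_{Z^\perp},f(v))$, and
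\item $(v_V,\hat v_V)$ is independent of $v_{V^\perp}$.
\end{itemize}
Let $v'=\rho\hat v+\sqrt{1-\rho^2}\,\tilde v$, where $\tilde v$ is independent of the rest and has law $\mu$. By the Cameron--Martin formula and the convexity of relative entropy, the law of $(v,v')$ is $D_0\mu_\rho$ for a function $D_0$ of $(w_V,w'_V)$ which satisfies
\[
\int D_0\log D_0\,d\mu_\rho\le\frac{\rho^2\,\bbE\|v-\hat v\|^2}{2(1-\rho^2)}\le C:=\frac{\log k}{1-\rho^2}.
\]
The variables $w$ and $\tilde w$ identify $(Y\times Y,\mu_\rho)$ with the Gaussian space of $K\oplus K$. Let $D=U_\rho D_0$, computed in this space. Then $D\mu_\rho$ is the law of
\[
(w,w')=\rho(v,v')+\sqrt{1-\rho^2}\,(u,u'),
\]
where $(u,u')$ is independent of the rest and has law $\mu_\rho$.

(a) Each of the pairs $(v,v'_{Z^\perp})$ and $(v_{Z^\perp},v')$ has the same law as under $\mu_\rho$. Hence so does each of $(w,w'_{Z^\perp})$ and $(w_{Z^\perp},w')$.

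(b) For $M>1$ let $h=\min(D_0,M)$. Then $\|D_0-h\|_1\le(C+1)/\log M$. On the $n$-th chaos, substitution by $T$ acts as $(T\oplus T)^{\otimes n}$, which is within $n\|T-\id_V\|$ of the inclusion. Since $n\rho^n\le(1-\rho)^{-1}$, we have
\[
\|(U_\rho h)^T-U_\rho h\|_2\le M\|T-\id_V\|/(1-\rho).
\]
So we can take $\omega(t)=\inf_{M>1}\bigl(2(C+1)/\log M+Mt/(1-\rho)\bigr)$.

(c) Given $v_{Z^\perp}$, the variables $x_0(v)$ and $x_0(\hat v)$ are independent and identically distributed. So $\|x_0(v)-x_0(\hat v)\|_2=\sqrt2\,\|x_0-E_{Z^\perp}x_0\|_2$, and
\[
\|x(v)-x(\hat v)\|_2\ge\|x-E_{Z^\perp}x\|_2-3\|x-x_0\|_2.
\]
The pairs $(v,w)$ and $(\hat v,w')$ have laws $\mu_\rho$ and $\mu_{\rho^2}$, and $d_\rho\le d_{\rho^2}$. The triangle inequality completes the proof.
\end{proof}

By (a), the coupling $D\mu_\rho$ agrees with $\mu_\rho$ on $Z^\perp$. Hence
\begin{equation}\label{E.lin}
d_{D\mu_\rho}(w(\xi))\le\sqrt{2-2\rho}\,\|\xi\|+2\|p_Z\xi\|\qquad\text{for all }\xi\in K.
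\end{equation}

\section{A Gaussian Markov chain on a tree}\label{S.Tree}

Let $H$ be the real Hilbert space with orthonormal basis $\xi_\alpha,\eta_\alpha$, where $\alpha$ ranges over the finite binary sequences. Write
\[
\theta_n=1/(n+1),\qquad \eta^1_\alpha=\eta_\alpha,\qquad\eta^2_\alpha=\eta_{\alpha0},\qquad\eta^3_\alpha=\eta_{\alpha1}.
\]
Let $H_0$ be the closed span of all $\xi_\alpha$. For $i=1,2,3$ let $H_i$ be the closed span of all $\xi_\alpha+\theta_{|\alpha|}\eta^i_\alpha$. Let $p_i$ be the projection to $H_i$. Then $H_0\cap H_1=\{0\}$, and $p_i-p_0$ is compact because $\theta_n\to0$.

Let $\Gamma=\Lambda_0*\Lambda_1*\Lambda_2*\Lambda_3$, where each $\Lambda_i$ is free on two generators. Let $S$ consist of the eight generators and their inverses, and let $p(s)=p_i$ for $s\in S\cap\Lambda_i$. We identify $\Gamma$ with its Cayley tree, whose edges are the pairs $\{\gamma,\gamma s\}$. The process that we are about to define places a Gaussian vector over $H$ at each vertex. Along an edge labelled $s$, its $p(s)$-part is kept and the rest is sampled afresh.

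For $\gamma\ne1$ with last letter $s$, let $I_\gamma$ be a copy of $(1-p(s))H$, identified with it by $\iota_\gamma$. Let
\[
K=H\oplus\bigoplus_{\gamma\ne1}I_\gamma .
\]
Define isometries $J_\gamma\colon H\to K$ by letting $J_1$ be the inclusion and
\[
J_{\gamma s}=J_\gamma p(s)+\iota_{\gamma s}(1-p(s))\qquad\text{if }|\gamma s|>|\gamma|.
\]
For every $\gamma$ and every reduced word $s_1\cdots s_r$ we have
\[
J_\gamma^*J_{\gamma s_1\cdots s_r}=p(s_1)\cdots p(s_r).
\]
This follows by induction on $r$, by applying the recursion at the endpoint of the geodesic that is farther from $1$. The right-hand side does not depend on $\gamma$, and so $\pi(\gamma)J_{\gamma'}=J_{\gamma\gamma'}$ defines an orthogonal representation of $\Gamma$ on $K$. Let $\Gamma$ act on the Gaussian space of $K$ by $\gamma x=x^{\pi(\gamma)}$, and let
\[
P=L^\infty(Y)\rtimes\Gamma.
\]

For $C\subseteq\Gamma$ let $K(C)$ be the closed span of the spaces $J_\gamma H$ with $\gamma\in C$. If $C$ is a subtree containing $1$, then $K(C)=H\oplus\bigoplus_{1\neq\gamma\in C}I_\gamma$. For an edge $b=\{\gamma,\gamma s\}$ let $H_b=J_\gamma p(s)H=J_{\gamma s}p(s)H$.

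\begin{lemma}\label{L.pi}
The representation $\pi$ has the following properties.
\begin{enumerate}
\item If removing the edge $b$ splits $\Gamma$ into $C$ and $C'$, then $K(C)\ominus H_b$ is orthogonal to $K(C')$.
\item The restriction of $\pi$ to $\Lambda_i$ is trivial on $H_i$ and is a multiple of the regular representation on $K\ominus H_i$.
\item The operators $(\pi(\gamma)-1)p_0$ and $p_{H_b}-p_0$ are compact for all $\gamma$ and $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By translating we may assume that $b=\{1,s\}$ and $1\in C$. Then $K(C')=H_b\oplus\bigoplus_{\gamma\in C'}I_\gamma$.

(2) Since $J_sp(s)=J_1p(s)$, the group $\Lambda_i$ fixes $H_i$ pointwise. Let $C$ be the set of reduced words that do not begin with a letter from $\Lambda_i$. The sets $\gamma C$, for $\gamma\in\Lambda_i$, partition $\Gamma$, and any two of them are separated by an edge $b$ with $H_b=H_i$. By (1), $K\ominus H_i$ is the orthogonal sum of the spaces $\pi(\gamma)(K(C)\ominus H_i)$.

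(3) For $s\in S$ the operator $(\pi(s)-1)p_0=(\pi(s)-1)(p_0-p(s))$ is compact. The first assertion follows by induction on $|\gamma|$. The second follows because $p_{H_b}=\pi(\gamma)p(s)\pi(\gamma)^*$ for $b=\{\gamma,\gamma s\}$.
\end{proof}

By (2), every finite-dimensional $\pi$-invariant subspace is included in $H_0\cap H_1=\{0\}$. The Gaussian action is therefore ergodic. As $\Gamma$ has infinite conjugacy classes, $P$ is a separable II$_1$ factor.

We need two facts about almost invariant couplings. The first is a necessary condition for almost invariance, and the second is a method for constructing such couplings.

\begin{lemma}\label{L.ind}
Suppose $(\nu_j)$ is admissible and $V=H_i$ for some $i\le 3$. Then the law of $(w_{V^\perp},w'_V)$ under $\nu_j$ converges in total variation to the product of its marginals. The same holds for $(w_V,w'_{V^\perp})$.
\end{lemma}

\begin{proof}
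By Lemma~\ref{L.pi}(2), $\Lambda_i$ fixes $w'_V$ and acts on $w_{V^\perp}$ as a Bernoulli shift. Since $\Lambda_i$ is nonamenable, there is $c$ such that every square-integrable function $h$ of $w_{V^\perp}$ satisfies
\[
\|h-\textstyle\int h\|_2^2\le c\sum_{s\in S\cap\Lambda_i}\|sh-h\|_2^2 .
\]
Fix a coupling $\nu$ and let $\delta=\sum_{s\in S\cap\Lambda_i}\|s\nu-\nu\|$. Let $(B_l)$ be a finite partition into events determined by $w'_V$, and let $h_l=\nu(B_l\mid w_{V^\perp})$. Then
\[
\sum_{s,l}\|s\sqrt{h_l}-\sqrt{h_l}\|_2^2\le\sum_{s,l}\|sh_l-h_l\|_1\le\delta .
\]
With $c_l=\int\sqrt{h_l}$ we get $\sum_l\|\sqrt{h_l}-c_l\|_2^2\le c\delta$. The Cauchy--Schwarz inequality gives $\sum_l\|h_l-c_l^2\|_1\le2\sqrt{c\delta}$, and hence $\sum_l\|h_l-\int h_l\|_1\le4\sqrt{c\delta}$. The supremum of the last sum over all partitions is the total variation distance in question. The second assertion follows by symmetry.
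\end{proof}

In the following $F$ is a ball in $\Gamma$ centered at $1$, $\partial F$ is the finite set of edges with exactly one endpoint in $F$, and $\beta=1/|F^2|$.

\begin{lemma}\label{L.glue}
Suppose $D$ and $D_b$, for $b\in\partial F$, are nonnegative functions of $(w_{K(F)},w'_{K(F)})$. Suppose that $D\mu_\rho$ is a coupling and that, with expectations taken in $\mu_\rho$,
\[
\bbE|D_b-D|\le\delta,\qquad \bbE(D_b\mid w,w'_{H_b})=\bbE(D_b\mid w_{H_b},w')=1 .
\]
Then there are couplings $\nu^*$ and $\nu^g$, for $g\in F$, such that $\nu^*$ agrees with $\mu_\rho$ on $H$, $\nu^g$ agrees with $g(D\mu_\rho)$ on $K(gF)$, and
\[
\nu=(1-\beta|F|)\nu^*+\beta\sum_{g\in F}\nu^g
\]
satisfies $\|s\nu-\nu\|\le2\delta$ for all $s\in S$.
\end{lemma}

\begin{proof}
Fix $G\subseteq\Gamma$ such that the \emph{blocks} $gF$, for $g\in G$, are disjoint, and fix a vertex $o$. For $g\in G$ let $D_g^o=gD$ if $o\in gF$. Otherwise let $D^o_g=gD_b$, where $gb$ is the edge through which the geodesic from $o$ enters $gF$. Call a finite subtree $B$ \emph{full} if it includes every block that it meets. For a full subtree $B\ni o$ let
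\[
\Pi^o_B=\prod_{g\in G,\ gF\subseteq B}D^o_g .
\]
Suppose a block $gF$ is disjoint from $B$ and joined to it by the edge $gb$. By Lemma~\ref{L.pi}(1), $K(B)\ominus H_{gb}$ is orthogonal to $K(gF)$. Writing $w'=\rho w+\sqrt{1-\rho^2}\,\tilde w$, we see that
\begin{equation}\label{E.Markov}
\bbE(D^o_g\mid w,w'_{K(B)})=\bbE(D^o_g\mid w,w'_{H_{gb}})=1,
\end{equation}
and likewise with $w$ and $w'$ interchanged.

The smallest full subtree containing $o$ is $\{o\}$ or a block. One passes from a full subtree to any larger one by successively adding adjacent blocks and adjacent vertices that lie in no block. By \eqref{E.Markov} and induction, each $\Pi_B^o\mu_\rho$ is a coupling, and it agrees on $K(B)$ with $\Pi^o_{B'}\mu_\rho$ for every full $B'\supseteq B$. By Kolmogorov's extension theorem there is a unique coupling $\nu^{G,o}$ that agrees with $\Pi_B^o\mu_\rho$ on $K(B)$ for all such $B$. Clearly $\gamma\nu^{G,o}=\nu^{\gamma G,\gamma o}$.

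We claim that $\|\nu^{G,1}-\nu^{G,s}\|\le2\delta$ for $s\in S$. Let $B$ be the smallest full subtree containing $1$ and $s$. For blocks outside $B$ we have $D_g^1=D_g^s$. By \eqref{E.Markov}, therefore,
\[
\|\nu^{G,1}-\nu^{G,s}\|=\bbE|\Pi^1_B-\Pi^s_B| .
\]
This is $0$ if $1$ and $s$ lie in the same block or if neither lies in a block. It is at most $\delta$ if exactly one of them lies in a block. If they lie in distinct blocks $gF$ and $hF$, respectively, then $\Pi_B^1=D^1_gD^1_h$ and $\Pi_B^s=D^s_gD^s_h$. By \eqref{E.Markov} each of these is within $\delta$ of $D^s_gD^1_h$ in $L^1(\mu_\rho)$. This proves the claim.

Now label the vertices by independent uniform elements of $[0,1]$, and let $G$ be the set of all $g$ whose label is the largest in $gF^2$. The blocks are disjoint, the law of $G$ is $\Gamma$-invariant, and each $g$ belongs to $G$ with probability $\beta$. Let $\nu$ be the average of $\nu^{G,1}$. Then $s\nu$ is the average of $\nu^{G,s}$, and so $\|s\nu-\nu\|\le2\delta$. The events $g\in G$, for $g\in F$, are disjoint, and one of them occurs exactly when $1$ lies in a block. Conditioning on each of these events, and on the complement of their union, gives $\nu^g$ and $\nu^*$.
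\end{proof}

\section{Proof of Theorem~\ref{T4}}

The factor $P$ was defined in \S\ref{S.Tree}. We first show that almost invariant couplings close to the diagonal cannot decorrelate the variables $w(\xi_\alpha)$, $|\alpha|=n$, \emph{on average}. (For groups, Tessera showed in \cite{Te} that the failure of the Haagerup property is always witnessed by averages.) We then show that the individual members of a bounded set which is not precompact can nevertheless be moved, each by its own coupling.

\begin{lemma}\label{L.notH}
The factor $P$ does not have the Haagerup property.
\end{lemma}

\begin{proof}
Let $(\nu_j)$ be admissible. For families of vectors $a=(a_\alpha)$ and $b=(b_\alpha)$ write
\[
[a,b]_n=2^{-n}\sum_{|\alpha|=n}w(a_\alpha)w'(b_\alpha),\qquad r_n=[\xi,\xi]_n .
\]
By bilinearity, for $i=1,2,3$ we have
\begin{equation}\label{E.bracket}
\theta_n\bigl([\eta^i,\eta^i]_n-r_n\bigr)=[\eta^i-\theta_n\xi,\xi+\theta_n\eta^i]_n-[\eta^i,\xi]_n+\theta_n^2[\xi,\eta^i]_n .
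\end{equation}
Let $(e_n)$ be one of the nine sequences of brackets on the right-hand side. There is a space $V$, equal to $H_i$ or to $H_0$ and independent of $n$, such that one of the two families in $e_n$ lies in $V$ and the other lies in $V^\perp$. So the entire sequence $(e_n)$ is a function of one of the pairs in Lemma~\ref{L.ind}. Each family consists of orthogonal vectors of norm at most $\sqrt2$. Under the product law we therefore have $\|e_n\|_2\le2\cdot2^{-n/2}$, and $\sum_n|e_n|/\theta_n$ converges almost surely.

By Lemma~\ref{L.ind} and \eqref{E.bracket}, there is $m$ such that for all large $j$ the event
\[
\sum_{n\ge m}\sum_{i=1}^3\bigl|[\eta^i,\eta^i]_n-r_n\bigr|\le\frac1{10}
\]
has $\nu_j$-probability at least $1-10^{-3}$. Since
\[
2[\eta^1,\eta^1]_{n+1}=[\eta^2,\eta^2]_n+[\eta^3,\eta^3]_n,
\]
on this event $|r_n-r_m|\le1/10$ for all $n\ge m$. The fourth moment of a standard Gaussian variable is $3$, and so $\|r_n\|_2\le\sqrt3$ under every coupling. Hence for all large $j$ and all $n\ge m$,
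\[
\int|r_n-r_m|\,d\nu_j\le\frac1{10}+2\sqrt3\cdot10^{-3/2}<\frac14 .
\]
By admissibility $\int r_m\,d\nu_j\to1$. For all large $j$ we thus have $\int r_n\,d\nu_j\ge1/2$ for every $n\ge m$. The variables $w(\xi_\alpha)$ are orthonormal, and so the bilinear form of such a $\nu_j$ is not compact. Lemma~\ref{L.coup}(2) completes the proof.
\end{proof}

By Lemma~\ref{L.coup}(1), it remains to prove that every stable subset $X$ of the unit ball of $L^\infty(Y)$ is precompact. Fix such an $X$.

Suppose couplings $\nu_j$ satisfy $\|s\nu_j-\nu_j\|\to0$ for $s\in S$, and $d_{\nu_j}(w(\xi))\to0$ for all basis vectors $\xi$ of $H$. Then $(\nu_j)$ is admissible. Indeed, the bounded functions $x$ with $d_{\nu_j}(x)\to0$ form a $\Gamma$-invariant von Neumann algebra that contains $\exp(iw(\xi))$ for all $\xi\in H$.

Call $(\nu_j)$ \emph{$\rho$-admissible} if $\|s\nu_j-\nu_j\|\to0$ for $s\in S$ and
\[
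\limsup_jd_{\nu_j}(w(\xi))\le\sqrt{2-2\rho}\,\|\xi\|\qquad\text{for }\xi\in H.
\]
For every $\e>0$ and all $\rho$ close enough to $1$, every $\rho$-admissible sequence satisfies
\begin{equation}\label{E.stable}
\limsup_j\,\sup_{x\in X}d_{\nu_j}(x)<\e .
\end{equation}
Otherwise we could take counterexamples with $\rho\to1$ and choose one term from each, obtaining an admissible sequence that contradicts the stability of $X$. The constant sequence $\mu_\rho$ is $\rho$-admissible, and so
\begin{equation}\label{E.OU}
\lim_{\rho\to1}\,\sup_{x\in X}d_\rho(x)=0 .
\end{equation}

The next three lemmas reduce $X$, up to a small error, to functions of finitely many Gaussian variables. The first uses random cuts of the tree, in the spirit of the work of Cornulier, Stalder and Valette on wreath products (\cite{CSV}).

\begin{lemma}\label{L.1}
For every $\e>0$ there is a ball $F$ centered at $1$ such that $\|x-E_{K(F)}x\|_2\le\e$ for all $x\in X$.
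\end{lemma}

\begin{proof}
Keep each edge of $\Gamma$ independently with probability $t<1$, and let $C$ be the component of $1$. Let $\nu^C$ be the coupling in which $w$ and $w'$ are equal on $K(C)$ and independent on $K(C)^\perp$. Let $\nu_t$ be the average of $\nu^C$. The coupling $s\nu_t$ is obtained in the same way from the component of $s$, which is equal to $C$ with probability $t$. So $\|s\nu_t-\nu_t\|\le2(1-t)$. Also $d_{\nu_t}(w(\xi))=0$ for $\xi\in H$. By stability we can fix $t$ such that $d_{\nu_t}\le\e$ on $X$.

Let $F$ be the ball of radius $r$, where $t^r\le1/2$. The variables $w_H$ and $w_{I_\gamma}$ are independent. Every $x\in L^2(\mu)$ therefore has an orthogonal decomposition $x=\sum_Ax_A$, indexed by the finite sets $A\subseteq\Gamma\setminus\{1\}$, such that $E_{K(C)}x=\sum_{A\subseteq C}x_A$ for every subtree $C\ni1$. If $A\not\subseteq F$ then $A\subseteq C$ with probability at most $1/2$. Hence
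\[
d_{\nu_t}(x)^2=2\,\bbE\|x-E_{K(C)}x\|_2^2\ge\sum_{A\not\subseteq F}\|x_A\|_2^2=\|x-E_{K(F)}x\|_2^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{L.2}
For every $\e>0$ there is a finite-dimensional $W\subseteq K\ominus H_0$ such that $\|x-E_{H_0\oplus W}x\|_2\le18\e$ for all $x\in X$.
\end{lemma}

\begin{proof}
Let $F$ be as in Lemma~\ref{L.1} and $\beta=1/|F^2|$. Let $(W_j)$ be an increasing sequence of finite-dimensional spaces whose union is dense in $K(F)\ominus H_0$, and let $Z_j=K(F)\ominus(H_0\oplus W_j)$. Then $p_{Z_j}\to0$ strongly and $E_{H_0\oplus W_j}=E_{K(F)}E_{Z_j^\perp}$. If no $W_j$ is as required, then there are $x_j\in X$ such that
\[
\|x_j-E_{Z_j^\perp}x_j\|_2>17\e .
\]
Rounding the values of $E_{K(F)}x_j$ gives a function $f_j$ of $w_{K(F)}$ such that $\|x_j-f_j\|_2\le2\e$ and $f_j$ has at most $k$ values, where $k$ depends only on $\e$. Fix $\rho$ such that $d_{\rho^2}\le\e$ on $X$ and \eqref{E.stable} holds with $\sqrt\beta\,\e$ in place of $\e$.

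Let $D_j$ be given by Lemma~\ref{L.Tal} for $Z_j\subseteq K(F)$ and $f_j$. By (c) of that lemma, $d_{D_j\mu_\rho}(x_j)\ge9\e$, and so $d_{D_j\mu_\rho}(f_j)\ge5\e$. It follows that
\begin{equation}\label{E.move}
d_\nu(x_j)\ge\e\quad\text{for every coupling $\nu$ that agrees with $D_j\mu_\rho$ on $K(F)$.}
\end{equation}

Fix $b\in\partial F$ and note that $H_b\subseteq K(F)$. Since $p_0p_{Z_j}=0$, Lemma~\ref{L.pi}(3) implies $\|p_{H_b}p_{Z_j}\|\to0$. Hence for large $j$ the space $(1-p_{H_b})Z_j$ is closed, and the distance from its projection to $p_{Z_j}$ tends to $0$. Close projections are conjugate by an orthogonal operator close to the identity. So for large $j$ there are orthogonal operators $T_{j,b}$ on $K(F)$ such that
\[
T_{j,b}Z_j\perp H_b\qquad\text{and}\qquad\|T_{j,b}-1\|\to0.
\]
By (a) and (b) of Lemma~\ref{L.Tal}, the functions $D_j$ and $D_j^{T_{j,b}}$ satisfy the assumptions of Lemma~\ref{L.glue} with constants $\delta_j\to0$. Let $\nu_j$ be the resulting couplings. For $\xi\in H$ and $g\in F$ we have $H\subseteq K(gF)$, and \eqref{E.lin} gives
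\[
d_{\nu_j^g}(w(\xi))\le\sqrt{2-2\rho}\,\|\xi\|+2\|p_{Z_j}\pi(g^{-1})\xi\| .
\]
Also $d_{\nu_j^*}(w(\xi))=\sqrt{2-2\rho}\,\|\xi\|$. The sequence $(\nu_j)$ is therefore $\rho$-admissible. But \eqref{E.move} applies to $\nu_j^1$, and so $d_{\nu_j}(x_j)\ge\sqrt\beta\,\e$. This contradicts the choice of $\rho$.
\end{proof}

Enumerate the basis $(\xi_\alpha)$ of $H_0$ as $\xi_1,\xi_2,\dots$. Let $H_0^{\le n}$ be the span of its first $n$ vectors and let $H_0^{>n}=H_0\ominus H_0^{\le n}$.

\begin{lemma}\label{L.3}
$\lim_n\sup_{x\in X}\|x-E_{K\ominus H_0^{>n}}x\|_2=0$.
\end{lemma}

\begin{proof}
The norms in question decrease with $n$. If the assertion fails, then there are $\e>0$ and $x_j\in X$ such that $\|x_j-E_{K\ominus H_0^{>n}}x_j\|_2>12\e$ for all $n\le j$. By Lemma~\ref{L.2} and \eqref{E.OU} there are a finite-dimensional $W\perp H_0$ and $r\in\bbN$ such that each $x_j$ is within $\e$ of its orthogonal projection $y_j$ to the Wiener chaoses of degree at most $r$ over $W\oplus H_0$.

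Expand $y_j$ in products of Hermite polynomials, and let $\sigma_l(j)$ be the squared norm of the part that involves $w(\xi_l)$. Each product involves at most $r$ variables, and so $\sum_l\sigma_l(j)\le r$. After passing to a subsequence we may assume that $\sigma_l(j)\to\sigma_l$ for every $l$. Fix $n$ such that $\sum_{l>n}\sigma_l<\e^2$. For large $j$ we can choose $n\le n_j\le j$ so that $n_j\to\infty$ and
\[
\sum_{n<l\le n_j}\sigma_l(j)<\e^2.
\]
Let $Z_j=H_0^{>n_j}$, and let $h_1,\dots,h_N$ be a real orthonormal basis for the polynomials of degree at most $r$ over $W\oplus H_0^{\le n}$. Then $x_j$ is within $2\e$ of the space of all sums $\sum_{l\le N}h_lz_l$, where the $z_l$ are functions of $w_{Z_j}$. The nearest point of this space is given by $z_l=E_{Z_j}(h_lx_j)$, and $|z_l|\le\|h_l\|_1\le1$. Rounding the vector $(z_l)_{l\le N}$ gives a function $f_j$ of $w_{Z_j}$, with values in a fixed finite subset of $\bbC^N$, such that $x_j$ is within $3\e$ of a function of $f_j$ and $w_{Z_j^\perp}$.

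Fix $\rho$ such that $d_{\rho^2}\le\e$ on $X$ and \eqref{E.stable} holds. Let $D_j$ be given by Lemma~\ref{L.Tal} for $Z=V=Z_j$ and $f_j$, and let $\nu_j=D_j\mu_\rho$. By (c) of that lemma,
\[
d_{\nu_j}(x_j)\ge12\e-2\e-9\e=\e.
\]
For $s\in S$, Lemma~\ref{L.pi}(3) implies $\|(\pi(s)-1)p_{Z_j}\|\to0$. By (b), therefore, $\|s\nu_j-\nu_j\|=\bbE|D_j^{\pi(s)}-D_j|\to0$. Together with \eqref{E.lin} this shows that $(\nu_j)$ is $\rho$-admissible, contradicting \eqref{E.stable}.
\end{proof}

By Lemma~\ref{L.2}, Lemma~\ref{L.3} and \eqref{E.OU}, the identity is approximated uniformly on $X$ by operators of the form $U_\rho E_{W\oplus H_0^{\le n}}$ with $W$ finite-dimensional. These operators are compact on $L^2(\mu)$, and so $X$ is precompact. Thus $P$ satisfies (4) of Theorem~\ref{T1}, and with Lemma~\ref{L.notH} this proves Theorem~\ref{T4}. \qed

\section{Concluding remarks}\label{S.CR}

Amenability is recovered if \eqref{B} is required of all embeddings. This is a quick consequence of results of Popa.

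\begin{prop}
A separable tracial von Neumann algebra $P$ is amenable if and only if every embedding of $P$ into an ultraproduct II$_1$ factor satisfies \eqref{B}.
\end{prop}

\begin{proof}
The direct implication is \cite[Theorem~2.1]{Po14}. Suppose $P$ is not amenable, and fix a nonzero central projection $z$ such that $Pz$ has no amenable direct summand. Let $B=P\mathbin{\bar\otimes}L(\bbZ)$ and $N=B*L(\bbF_2)$. The $P$-bimodule $L^2(N)\ominus L^2(B)$ is a multiple of the coarse bimodule. Popa's spectral gap argument (\cite{Po07}) therefore gives $z(P'\cap N^\cU)\subseteq B^\cU$. Hence $z\otimes L(\bbZ)$ commutes with $P'\cap N^\cU$, although it is not included in $P$.
\end{proof}

By Theorem~\ref{T4}, the sufficient condition in Corollary~\ref{C2} is not necessary. The necessary condition in it is not sufficient either. Let $Q$ be an infinite quotient of $\bbF_d$ with property (T), and let $G=(\bigoplus_Q\bbZ/2)\rtimes\bbF_d$. By \cite[Theorems~0.2 and~3.1]{CI}, $L(G)$ has no diffuse subalgebra with relative property (T), while $G$ has an infinite subset with relative property (T). The corresponding unitaries form a rigid orthonormal set, because $g\mapsto\tau(\Phi(u_g)u_g^*)$ is positive definite for every Markov map $\Phi$. By Theorem~\ref{T1}, every copy of $L(G)$ in an ultraproduct II$_1$ factor has nonseparable relative bicommutant.

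In Theorem~\ref{T1} we are free to choose the ambient ultraproduct. For $R^\cU$ we have the necessary condition (4) and the examples of Theorem~\ref{T3}, but no characterization.

\begin{question}
Does every separable subalgebra of $R^\cU$ that satisfies \eqref{B} have the Haagerup property? Does every separable subalgebra of $R^\cU$ with the Haagerup property have an embedding into $R^\cU$ that satisfies \eqref{B}?
\end{question}

\end{document}
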